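\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\med}{\mathrm{med}}
\newcommand{\LR}[1]{\langle #1\rangle}

\title[Unbounded Sobolev orbits on the torus]{Unbounded Sobolev orbits for a quadratic Schr\"odinger system on the two dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bourgain's question on the existence of unbounded Sobolev orbits is answered affirmatively for the quadratic Schr\"odinger system of second harmonic generation on the two dimensional torus, for a dense set of dispersion ratios $\kappa>\frac12$.
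For every $s\in(0,1)\cup(1,2)$, a dense $G_\delta$ set of data in $H^s$ gives global solutions with unbounded $H^s$ norm, although all orbits in $L^2$ and in $H^1$ are bounded.
The proof combines a geometric count of resonant frequencies, an arithmetic separation of high from low frequencies, and a cascade governed by the Toda lattice.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of solutions to the system
\begin{equation}\label{S}
\begin{cases}
i\partial_tu+\Delta u=v\bar u, & u:\R\times\T^2_\gamma\to\C,\\
i\partial_tv+\kappa\Delta v=\frac12u^2, & v:\R\times\T^2_\gamma\to\C,\\
(u,v)|_{t=0}=U_0\in H^s,
\end{cases}
\end{equation}
where $\kappa>0$ and $\T^2_\gamma:=(\R/2\pi\gamma_1\Z)\times(\R/2\pi\gamma_2\Z)$.
Functions on the torus are expanded as $\varphi=\sum_k\widehat\varphi(k)e^{ik\cdot x}$ over the lattice $\Lambda:=\gamma_1^{-1}\Z\times\gamma_2^{-1}\Z$.
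For a pair $U=(u,v)$ we use the norm
\[
\|U\|_{H^s}^2:=\sum_{k\in\Lambda}\LR{k}^{2s}\big(|\widehat u(k)|^2+|\widehat v(k)|^2\big),\qquad \LR{k}:=(1+|k|^2)^{1/2}.
\]

Systems of this form describe a wave and its second harmonic in a medium with quadratic response; see \cite{BDST}, and \cite{HOT} for the theory on Euclidean space.
The system is Hamiltonian and conserves
\[
\int\big(|u|^2+2|v|^2\big)\,dx,\qquad \int\big(|\nabla u|^2+\kappa|\nabla v|^2+\operatorname{Re}(\bar vu^2)\big)\,dx.
\]
The cubic term is $O(\|U\|_{L^2}^2\|U\|_{H^1})$, so these quantities bound the $L^2$ and $H^1$ norms for all time, for data of any size.

Whether higher norms stay bounded in such a situation is a basic question on dispersive equations in compact domains.
Bourgain \cite{B00} asked it for the cubic defocusing Schr\"odinger equation on the torus: is there a global solution in $H^s$, $s>1$, with $\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty$?
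Colliander, Keel, Staffilani, Takaoka, Tao \cite{CKSTT} constructed solutions on $\T^2$ whose norm grows by any prescribed finite factor.
Their result was made quantitative by Guardia, Kaloshin \cite{GK}, and was extended to irrational tori in \cite{GiG} and to neighborhoods of finite gap solutions, with $0<s<1$, in \cite{GHHMP}.
In these works the solution depends on the prescribed factor.

Much less is known about a single orbit with infinite growth.
Hani \cite{H} observed that it would follow, by Baire's theorem, from finite growth near \emph{every} datum, and he obtained unbounded orbits for certain nonlocal modifications of the cubic nonlinearity.
G\'erard, Grellier \cite{GG} proved generic unboundedness for the cubic Szeg\H{o} equation, which is nonlocal and completely integrable.
Hani, Pausader, Tzvetkov, Visciglia \cite{HPTV} treated the cubic equation on $\R\times\T^2$, where solutions decay.
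Finite time blow-up of energy-supercritical equations on tori, as in \cite{O}, is a different phenomenon.
To our knowledge, no unbounded orbit has been found for an autonomous, energy-subcritical Schr\"odinger equation or system on a compact manifold with a local polynomial nonlinearity and conservation laws controlling $H^1$.

We show that \eqref{S} has such orbits, and that they are generic.
Our assumption on the parameters is
\begin{equation}\label{R}
D:=\frac{\gamma_1^2}{\gamma_2^2}\in\Q,\qquad \kappa\ne1,\qquad 2\kappa-1=x^2+Dy^2\ \text{ for some }(x,y)\in\Q^2\setminus\{0\}.
\end{equation}
For each rational $D$, it holds for a dense set of $\kappa>\frac12$.
On the standard torus, $\kappa=\frac32,\frac52,3,5$ are examples.

\begin{thm}\label{main}
Assume \eqref{R}.

(i) For every $s\ge0$, the problem \eqref{S} is globally well-posed in $H^s$.

(ii) For every $s\in(0,1)\cup(1,2)$, the data $U_0\in H^s$ whose solutions satisfy
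\begin{equation}\label{unb}
\limsup_{t\to+\infty}\|U(t)\|_{H^s}=\limsup_{t\to-\infty}\|U(t)\|_{H^s}=\infty
\end{equation}
form a dense $G_\delta$ subset of $H^s$.
\end{thm}

The main assertion is (ii); part (i) ensures that the growth takes infinite time.
Thus, among the exponents $0\le s<2$, all orbits are bounded exactly when $s=0$ or $s=1$.
Solutions independent of the extra variables give unbounded orbits on tori of higher dimension as well.
Irrational parameters are reached by another category argument.

\begin{cor}\label{generic}
Let $1<s<2$.
For a residual set of $(\kappa,\gamma)\in(\frac12,\infty)\times(0,\infty)^2$, the conclusion of Theorem~\ref{main}~(ii) holds.
\end{cor}

We make no claim for $s\ge2$ or for the degenerate ratios $\kappa=\frac12$ and $\kappa=1$.
Our method does not settle Bourgain's question for the scalar cubic equation.

The growth is produced by resonant interactions.
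By a \emph{triple} we mean $(k_0;k_1,k_2)\in\Lambda^3$ with $k_0=k_1+k_2$.
It is \emph{resonant} if
\[
\Omega:=|k_1|^2+|k_2|^2-\kappa|k_0|^2
\]
vanishes.
In the variables $a_k:=e^{it|k|^2}\widehat u(k)$ and $b_k:=e^{it\kappa|k|^2}\widehat v(k)$, the system becomes
\begin{equation}\label{F}
i\dot a_{k_1}=\sum_{k_0-k_2=k_1}e^{it\Omega}\,b_{k_0}\overline{a_{k_2}},\qquad
i\dot b_{k_0}=\frac12\sum_{k_1+k_2=k_0}e^{-it\Omega}a_{k_1}a_{k_2}.
\end{equation}
Keeping only the terms with $\Omega=0$, we obtain the \emph{resonant system}
\begin{equation}\label{RS}
\dot z=\mathcal R(z),\qquad z=(a,b).
\end{equation}
Put $E_s(z):=\sum_k|k|^{2s}(|a_k|^2+|b_k|^2)$.

\begin{thm}\label{cascade}
Assume \eqref{R}, and let $s>0$, $s\ne1$, $G>0$.
There exist $T>0$ and a solution $Z$ of \eqref{RS} on $[0,T]$, supported in a fixed finite subset of $\Lambda\setminus\{0\}$, such that $E_s(Z(T))>G\,E_s(Z(0))>0$.
\end{thm}

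The article is organized as follows.
Section~\ref{sec2} collects arithmetic and geometric facts about $\Omega$, and Section~\ref{sec3} derives trilinear estimates from them.
Theorem~\ref{main} and Corollary~\ref{generic} are proved in Section~\ref{sec4}, assuming Theorem~\ref{cascade}.
The latter is proved in Section~\ref{sec5}.

We close the introduction with an outline of the argument.
We write $A\lec B$ for $A\le CB$, where $C$ may depend on $\kappa,\gamma,s$, and $A\sim B$ for $A\lec B\lec A$.

Our argument shares two ideas with Kishimoto's analysis \cite{Ki} of the periodic Zakharov system.
The first is that, in two dimensions, the free angle between frequencies creates resonances which are absent in one dimension.
Here it allows a mode of $v$ to be created by one pair of modes of $u$ and to decay into a pair with different lengths.
The second, which we take from \cite{Ki}, is that nearly resonant frequencies can be trapped in the intersection of a thin annulus and a thin plate, where lattice points can be counted without the factor $N^\e$ of the divisor bound.
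For \eqref{S} this gives well-posedness at the level of the conserved mass and shows that \eqref{RS} is a locally Lipschitz equation in $\ell^2$.
These two facts let us treat $s<1$ together with $s>1$.

Following the scheme of \cite{H}, we add to an arbitrary datum a copy of $Z(0)$ with frequencies multiplied by a large number $p$ and amplitudes multiplied by $p^{-s}$.
The copy needs a time of order $p^s$ to grow.
Over such a time the rest of the solution may be chaotic, and we cannot compare it with the unperturbed solution.
We therefore use nothing about it except an $H^s$ bound, assumed for contradiction.
Its low frequencies act on the copy at the rate $p^{-2}$, which is negligible when $s<2$.
Its high frequencies could be much larger than the copy and resonate with it.
This is excluded by taking for $p$ a prime that is inert in $\Q(\sqrt{-D})$: then no resonant triple connects $p\Lambda$ with its complement.

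\section{Settings, Preliminaries}\label{sec2}

Except in the proof of Corollary~\ref{generic}, we assume \eqref{R} and put $c:=\sqrt{2\kappa-1}$, so that $c>0$ and $c\ne1$.
By the scaling $U\mapsto\lambda^2U(\lambda^2t,\lambda x)$ we may take $\gamma_1=1$.
We identify $\R^2$ with $\C$, so that $\Lambda=\Z+i\sqrt D\,\Z$.
For a triple, $k_{\max}$ and $k_{\min}$ denote the largest and the smallest of $|k_0|,|k_1|,|k_2|$.
Completing squares gives
\begin{align}
\Omega&=2\Big(\Big|k_1-\frac{k_0}2\Big|^2-\frac{c^2|k_0|^2}4\Big),\label{id1}\\
\Omega&=(1-\kappa)\Big(\Big|k_0-\frac{k_1}{1-\kappa}\Big|^2-\frac{c^2|k_1|^2}{(1-\kappa)^2}\Big).\label{id2}
\end{align}
In particular, a triple is resonant if and only if $|k_1-k_2|=c|k_0|$.

\begin{lem}\label{basic}
(i) There is a positive integer $q$ such that $q\Omega\in\Z$ for all triples.

(ii) There is $\delta\in(0,\frac12)$ such that $k_{\min}\le\delta k_{\max}$ implies $|\Omega|\ge\delta k_{\max}^2$.

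(iii) Let $\e>0$ and $N\ge1$.
If one of $k_0,k_1,k_2$ and the value of $\Omega$ are prescribed, there are at most $C_\e N^\e$ triples with $k_{\max}\le N$.
\end{lem}

\begin{proof}
Part (i) holds because $D$ and $\kappa$ are rational.
For (ii), consider real triples with $k_{\max}=1$.
If $k_{\min}=0$, then $\Omega$ equals $2$ or $1-\kappa$, so the claim follows by compactness and homogeneity.
For (iii), clear denominators in \eqref{id1} or \eqref{id2}.
The equation becomes $X^2+D'Y^2=m$ in integers, with a fixed positive integer $D'$ and $m=O(N^2)$.
The divisor bound in $\Q(\sqrt{-D'})$ gives the estimate.
\end{proof}

The next lemma separates the high frequencies from the background.
The splitting of discrete resonances into independent classes is a familiar theme in wave turbulence; see \cite{Ka}.

\begin{lem}[Closed sublattices]\label{closed}
There is an infinite set $\mathcal P$ of primes with the following property.
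If $p\in\mathcal P$ and one member of a resonant triple lies in $p\Lambda$, then all three do.
\end{lem}

\begin{proof}
Let $\mathcal P$ consist of the odd primes which divide no numerator or denominator of $D$, $\kappa$, $1-\kappa$, and modulo which $-D$ is not a square.
This set is infinite, since $-D$ is not a rational square.
For $p\in\mathcal P$ and $k=m+i\sqrt D\,n$, the congruence $|k|^2=m^2+Dn^2\equiv0\pmod p$ forces $k\in p\Lambda$.
If $k_0\in p\Lambda$, then $\Omega\equiv2|k_1|^2$.
If $k_1\in p\Lambda$, then $\Omega\equiv(1-\kappa)|k_2|^2$, and the case of $k_2$ is symmetric.
Hence $\Omega=0$ puts a second member, and so the third, in $p\Lambda$.
\end{proof}

We now give a version of the annulus and plate count of \cite{Ki}.
Our annuli are thin enough for Jarn\'ik's observation \cite{J} on short arcs to apply.

\begin{lem}[Lattice points in a thin annulus]\label{count}
Let $1\le L\le R^{2/3}$, $\xi_0\in\R^2$, and $\mathcal A:=\{\xi:||\xi-\xi_0|^2-R^2|\le L\}$.

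(i) A disc of radius $\rho$ contains $O((1+\rho R^{-1/3})L^{1/2})$ points of $\Lambda\cap\mathcal A$.

(ii) A strip of width $\nu$ contains $O((1+\nu^{1/2}R^{1/6})L^{1/2})$ points of $\Lambda\cap\mathcal A$.
\end{lem}

\begin{proof}
Every point of $\mathcal A$ is within $L/R\le R^{-1/3}$ of the circle $|\xi-\xi_0|=R$.
A sector of $\mathcal A$ with angle $\eta R^{-2/3}$, $\eta\le1$, lies in a rectangle with sides $2\eta R^{1/3}$ and $3R^{-1/3}$.
Nondegenerate lattice triangles have area at least $\sqrt D/2$.
So, for a small fixed $\eta$, the lattice points in such a sector are collinear.
A line meets $\mathcal A$ in at most two segments of length $O(L^{1/2})$.
Each sector therefore contains $O(L^{1/2})$ lattice points.

It remains to count sectors.
In (i), the radial projection of the set to the circle lies in an arc of length $O(\rho+1)$.
In (ii), it lies in a strip of width $\nu+2R^{-1/3}$, hence in two arcs of length $O((R\nu)^{1/2}+R^{1/3})$.
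Each sector covers an arc of length $\eta R^{1/3}$, and both bounds follow.
\end{proof}

\section{Trilinear estimates}\label{sec3}

\subsection{Estimate for the nearly resonant interactions}

The arrangement of the Cauchy--Schwarz inequality below goes back to the $L^4$ bound for toral eigenfunctions \cite{Z}; see also \cite{KS}.
Related estimates without loss for other quadratic equations appear in \cite{LO,HKO}.

\begin{prop}\label{near}
There is a constant $C_0$ such that, for $L\ge1$ and nonnegative $f,g,h\in\ell^2(\Lambda)$,
\[
\sum_{|\Omega|\le L,\ k_{\max}\ge C_0L^2}h(k_0)f(k_1)g(k_2)\lec L^{5/12}\|f\|_{\ell^2}\|g\|_{\ell^2}\|h\|_{\ell^2}.
\]
\end{prop}

\begin{proof}
Consider the triples with $N\le k_{\max}<2N$, where $N\ge C_0L^2/2$ is dyadic.
If $C_0$ is large, Lemma~\ref{basic}~(ii) places all three frequencies in the shell $\{\delta N\le|k|<2N\}$.
These shells have bounded overlap, so it suffices to treat one $N$.

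For $k$ in the shell, let $E(k)$ be the set of $m\in\Lambda$ such that $m$ and $k-m$ lie in the shell and the triple $(k;m,k-m)$ has $|\Omega|\le L$.
This set is invariant under $m\mapsto k-m$.
By the Cauchy--Schwarz inequality in $k_0$, we have to prove
\begin{equation}\label{quart}
\sum_k\sum_{m,n\in E(k)}f(m)g(k-m)f(k-n)g(n)\lec L^{5/6}\|f\|_{\ell^2}^2\|g\|_{\ell^2}^2.
\end{equation}
Put $\rho:=(NL)^{1/3}$.
The substitution $(m,n)\mapsto(k-n,k-m)$ preserves $E(k)^2$ and $|m-n|$.

\textbf{(I)} $|m-n|\le\rho$.
We bound the summand by the mean of $f(m)^2g(k-m)^2$ and $f(k-n)^2g(n)^2$.
By the substitution, the contribution is at most
\[
\|f\|_{\ell^2}^2\|g\|_{\ell^2}^2\,\sup_{k,m}\#\{n\in E(k):|n-m|\le\rho\}.
\]
By \eqref{id1}, $E(k)$ lies in an annulus as in Lemma~\ref{count}, with $R\sim N$.
Part (i) of that lemma bounds the cardinality by $O(L^{1/3}L^{1/2})$.

\textbf{(II)} $|m-n|>\rho$.
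This time we use the mean of $f(m)^2g(n)^2$ and $f(k-n)^2g(k-m)^2$.
The contribution is at most
\[
\|f\|_{\ell^2}^2\|g\|_{\ell^2}^2\,\sup_{|m-n|>\rho}\#\{k:m,n\in E(k)\}.
\]
By \eqref{id2}, the condition $m\in E(k)$ confines $k$ to an annulus with $R\sim N$ and with $L$ replaced by a constant multiple of $L$.
Subtracting the conditions for $m$ and $n$, we also get
\[
\big|k\cdot(m-n)-|m|^2+|n|^2\big|\le L.
\]
So $k$ lies in a strip of width $\nu\le2L/\rho=2L^{2/3}N^{-1/3}$.
Lemma~\ref{count}~(ii) gives $O(L^{1/3}L^{1/2})$ points again, and \eqref{quart} follows.
\end{proof}

\begin{cor}\label{unique}
We have $\|\mathcal R(z)-\mathcal R(z')\|_{\ell^2}\lec(\|z\|_{\ell^2}+\|z'\|_{\ell^2})\|z-z'\|_{\ell^2}$.
Consequently, two componentwise solutions of \eqref{RS} on $[0,T]$ which are bounded in $\ell^2$ and have the same data coincide.
\end{cor}

\begin{proof}
Apply Proposition~\ref{near} with $L=1$ and use duality; only finitely many triples have $k_{\max}<C_0$.
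Uniqueness follows from the integral equation and Gronwall's inequality.
\end{proof}

\subsection{Estimate for general modulations}

Write $\zeta=(\tau,k)\in\R\times\Lambda$.
For $L_0,L_1,L_2\ge1$, let $L_{\min}\le L_{\med}\le L_{\max}$ be the same numbers in increasing order.

\begin{prop}\label{block}
Let $f_0,f_1,f_2\in L^2(\R\times\Lambda)$ be nonnegative.
Suppose that $f_0$ is supported in $\{|\tau+\kappa|k|^2|\le L_0\}$ and $f_j$ in $\{|\tau+|k|^2|\le L_j\}$ for $j=1,2$.
Then
\[
\iint_{\zeta_0=\zeta_1+\zeta_2}f_0(\zeta_0)f_1(\zeta_1)f_2(\zeta_2)\lec(L_0L_1L_2)^{5/12}\prod_{j=0}^2\|f_j\|_{L^2}.
\]
\end{prop}

\begin{proof}
In the domain of integration,
\begin{equation}\label{mod}
\Omega=(\tau_1+|k_1|^2)+(\tau_2+|k_2|^2)-(\tau_0+\kappa|k_0|^2),
\end{equation}
so $|\Omega|\le L:=3L_{\max}$.

\textbf{(I)} $k_{\max}\ge C_0L^2$.
For a fixed triple, the integral in the $\tau$ variables is $\lec L_{\min}^{1/2}\prod_j\|f_j(\cdot,k_j)\|_{L^2_\tau}$.
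Proposition~\ref{near} then gives the factor $L_{\min}^{1/2}L_{\max}^{5/12}\le(L_0L_1L_2)^{5/12}$.

\textbf{(II)} $k_{\max}<C_0L^2$.
Fix the variable $\zeta_j$ for which $L_j=L_{\max}$.
By \eqref{mod} and Lemma~\ref{basic}~(i), $\Omega$ takes $O(L_{\med})$ values.
By Lemma~\ref{basic}~(iii), each value allows $O(L_{\max}^{1/6})$ triples.
For each triple the remaining $\tau$ variable ranges over a set of measure $O(L_{\min})$.
The Cauchy--Schwarz inequality gives the factor
\[
(L_{\min}L_{\med})^{1/2}L_{\max}^{1/12}\le(L_0L_1L_2)^{1/3}L_{\max}^{1/12}\le(L_0L_1L_2)^{5/12}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{main} (i)]
Let $X^{s,b}$ be the Bourgain space \cite{B93} of pairs $(u,v)$, with the weight $\LR{k}^s\LR{\tau+|k|^2}^b$ for $u$ and $\LR{k}^s\LR{\tau+\kappa|k|^2}^b$ for $v$.
Put $\mathcal N(U,U'):=(v\overline{u'},\frac12uu')$.
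Since $\frac37>\frac5{12}$, we may sum Proposition~\ref{block} over dyadic modulations.
By duality and the triangle inequality for the frequencies,
\[
\|\mathcal N(U,U')\|_{X^{s,-3/7}}\lec\|U\|_{X^{s,3/7}}\|U'\|_{X^{0,3/7}}+\|U\|_{X^{0,3/7}}\|U'\|_{X^{s,3/7}},\qquad s\ge0.
\]
Fix $\frac12<b<\frac47$.
The Duhamel operator, smoothly cut off to $|t|\lec T\le1$, maps $X^{s,-3/7}$ to $X^{s,b}$ with norm $O(T^{4/7-b})$; see \cite[Lemma~2.1]{GTV}.
The contraction principle gives a local solution, unique in $X^{s,b}\subset C_tH^s$ and depending continuously on the data.
The bilinear estimate is linear in the higher norm, so the time of existence depends only on $\|U_0\|_{L^2}$.
The mass is conserved, by approximation with smooth solutions, and hence the solution is global.
\end{proof}

The next proposition says that the high Fourier coefficients of \emph{any} bounded solution follow the resonant system on the relevant time scale.

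\begin{prop}\label{approx}
Let $0<s<2$ and $\sigma:=\min\{\frac s2,2-s\}$.
Let $U$ be a solution with $\sup_{t\ge0}\|U(t)\|_{H^s}\le M$, and let $z=(a,b)$ be as in \eqref{F}.
Then, for $k\in\Lambda\setminus\{0\}$ and $t\ge0$,
\[
\Big|z_k(t)-z_k(0)-\int_0^t\mathcal R_k(z(t'))\,dt'\Big|\le C_M|k|^{-s-\sigma}\big(1+|k|^{-s}t\big).
\]
\end{prop}

\begin{proof}
Constants may depend on $M$ in this proof.
We suppress constant coefficients, complex conjugates and the distinction between $a$ and $b$, and write either equation of \eqref{F} as
\[
\dot z_k=\sum e^{\pm it\Omega}z_{k'}z_{k''},
\]
where $k',k''$ are the other members of the triple.
For fixed $k$, each of them determines the other, and one has length at least $|k|/2$.
The Cauchy--Schwarz inequality shows that the sum converges absolutely and that
\begin{equation}\label{crude}
|\dot z_k|\lec\LR{k}^{-s},\qquad k\in\Lambda.
\end{equation}
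Let $N:=|k|>0$.
Split $\dot z_k=\mathcal L_k+\mathcal H_k$, where $\mathcal L_k$ contains the terms with $\min\{|k'|,|k''|\}\le\delta N$.

\textbf{(I)} \emph{High-low interactions.}
In the finite sum $\mathcal L_k$, call the smaller frequency $k'$.
Then $|k''|\sim N$, and $|\Omega|\ge\delta N^2$ by Lemma~\ref{basic}~(ii).
We write $\mathcal L_k=\dot r_k-e_k$ with
\[
r_k:=\sum\frac{e^{\pm it\Omega}}{\pm i\Omega}z_{k'}z_{k''},\qquad
e_k:=\sum\frac{e^{\pm it\Omega}}{\pm i\Omega}\big(\dot z_{k'}z_{k''}+z_{k'}\dot z_{k''}\big).
\]
By \eqref{crude} and the Cauchy--Schwarz inequality,
\begin{equation}\label{re}
|r_k|\lec N^{-2-s},\qquad
|e_k|\lec N^{-2-s}\Big(\sum_{|k'|\le N}\LR{k'}^{-2s}\Big)^{1/2}\lec N^{-2s-\sigma}.
\end{equation}
Thus the integral of $\mathcal L_k$ obeys the required bound.

In $\mathcal H_k$ both frequencies exceed $\delta N$, so $|\mathcal H_k|\lec N^{-2s}$.
Consequently the corrected coefficients $w_k:=z_k-r_k$, $k\ne0$, satisfy
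\begin{equation}\label{slow}
|\dot w_k|=|\mathcal H_k-e_k|\lec|k|^{-2s},\qquad \sum_{k\ne0}|k|^{2s}|w_k|^2\lec1.
\end{equation}

\textbf{(II)} \emph{High-high interactions.}
All resonant terms belong to $\mathcal H_k$.
It remains to integrate $\mathcal H_k-\mathcal R_k(z)$, in which $|k'|\sim|k''|\gtrsim N$ and $|\Omega|\ge1/q$.
By \eqref{re}, replacing $z_{k'}z_{k''}$ with $w_{k'}w_{k''}$ changes this sum by
\[
\lec N^{-s}\Big(\sum_{|k'|>\delta N}|k'|^{-4-2s}\Big)^{1/2}\lec N^{-2s-1}.
\]
After the replacement we integrate each term by parts in time.
The boundary terms sum to $O(N^{-2s})$.
By \eqref{slow}, the new integrand is bounded by sums of the form
\[
\sum_{\Omega\ne0}\frac{|k'|^{-2s}|w_{k''}|}{|\Omega|}\lec N^{-s}\Big(\sum_{|k'|>\delta N,\ \Omega\ne0}\frac{|k'|^{-4s}}{\Omega^2}\Big)^{1/2}.
\]
On a dyadic shell $|k'|\sim K\gtrsim N$, Lemma~\ref{basic}~(i) and (iii) give $\sum_{\Omega\ne0}\Omega^{-2}\lec K^s$.
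The last display is therefore $O(N^{-5s/2})$.
Since $\sigma\le\frac s2<1$, all these errors are acceptable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (ii)]
For a positive integer $M$, put
\[
\mathcal B_M:=\Big\{U_0\in H^s:\sup_{t\ge0}\|U(t)\|_{H^s}\le M\Big\}.
\]
This set is closed by (i).
We claim that it has empty interior.

Suppose that $\mathcal B_M$ contains the ball with center $U_0$ and radius $\eta$.
By Theorem~\ref{cascade} and the symmetry $Z(\tau)\mapsto\lambda Z(\lambda\tau)$, there is a finitely supported solution $Z$ of \eqref{RS}, vanishing at frequency zero, with
\[
E_s(Z(0))<\eta^2,\qquad E_s(Z(T))>M^2.
\]
For $p\in\mathcal P$, let $U^p$ be the solution of \eqref{S} with
\[
U^p(0)=U_0+p^{-s}\sum_nZ_n(0)e^{ipn\cdot x}.
\]
The squared $H^s$ norm of the added term tends to $E_s(Z(0))$ as $p\to\infty$.
Hence $U^p(0)\in\mathcal B_M$ for large $p$.
Let $z^p$ be the corresponding solution of \eqref{F}, and define
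\[
Y^p_n(\tau):=p^sz^p_{pn}(p^s\tau)\quad(n\in\Lambda\setminus\{0\}),\qquad Y^p_0:=0.
\]
Then $E_s(Y^p(\tau))\le M^2$ for all $\tau\ge0$.
Moreover $Y^p_n(0)\to Z_n(0)$ for each $n$, because $|k|^s|\widehat{U_0}(k)|\to0$ as $|k|\to\infty$.

Fix $n\ne0$.
By Lemma~\ref{basic}~(ii), $\mathcal R_n$ is a finite sum involving only nonzero frequencies.
By Lemma~\ref{closed}, the resonant triples containing $pn$ are exactly $p$ times the resonant triples containing $n$.
Therefore $\mathcal R_{pn}(z^p(p^s\tau))=p^{-2s}\mathcal R_n(Y^p(\tau))$, and Proposition~\ref{approx} yields
\begin{equation}\label{limit}
Y^p_n(\tau)=Y^p_n(0)+\int_0^\tau\mathcal R_n(Y^p(\tau'))\,d\tau'+O(p^{-\sigma}),
\end{equation}
uniformly for $0\le\tau\le T$.

The integrand in \eqref{limit} is bounded uniformly in $p$.
By the Arzel\`a--Ascoli theorem and a diagonal argument, along a subsequence every $Y^p_n$ converges uniformly on $[0,T]$ to some $Y_n$.
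Passing to the limit in \eqref{limit}, we find that $Y$ solves \eqref{RS} with $Y(0)=Z(0)$.
Fatou's lemma gives $E_s(Y(\tau))\le M^2$ for every $\tau$, so $Y$ is bounded in $\ell^2$.
By Corollary~\ref{unique}, $Y=Z$.
This contradicts $E_s(Z(T))>M^2$ and proves the claim.

By Baire's theorem, the complement of $\bigcup_M\mathcal B_M$ is a dense $G_\delta$ set.
Solutions are bounded on compact time intervals, so this complement is exactly the set where the first limit in \eqref{unb} is infinite.
The symmetry $U(t)\mapsto\overline{U(-t)}$ gives the same conclusion for negative times, and we intersect the two sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{generic}]
Rescale the coordinates so that all problems are posed on the standard torus, with a fixed $H^s$ norm.
For $s>1$ the solutions are global for all parameters.
This follows from the $H^1$ bound, the estimate $\frac d{dt}\|U\|_{H^s}\lec\|U\|_{L^\infty}\|U\|_{H^s}$, and the Brezis--Gallouet inequality \cite{BG}, which gives $\|U\|_{L^\infty}\lec\log^{1/2}(2+\|U\|_{H^s})$ on bounded sets of $H^1$.

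The condition $\sup_{t\ge0}\|U(t)\|_{H^s}\le M$ is closed in $(\kappa,\gamma,U_0)$.
Indeed, along a convergent sequence of parameters and data satisfying it, each Fourier coefficient is uniformly Lipschitz in time.
A subsequence of the solutions thus converges in $L^2$, locally uniformly in time, to a weak solution with the same bound.
Such solutions are unique, by $H^s\subset L^\infty$ and Gronwall's inequality in $L^2$.

Hence, for each $M$ and each ball $B$ in a countable base of $H^s$, the parameters with $B\subset\mathcal B_M$ form a closed set.
By Theorem~\ref{main} it contains no parameter satisfying \eqref{R}, so it is nowhere dense.
Outside the union of these sets, every $\mathcal B_M$ is closed with empty interior, and we conclude as before.
\end{proof}

\section{Proof of Theorem~\ref{cascade}}\label{sec5}

As in \cite{CKSTT}, we arrange frequencies in generations, by means of products of complex numbers, and give equal amplitudes to the members of a generation.
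In our setting the product structure creates many additional resonances.
We keep all of them.
They form a hypercube, and near its middle level the dynamics is close to the Toda lattice.
Chains of a similar type appear in the physics of Langmuir waves \cite{ZMR}.

Let $\mathcal C:=\{\alpha\in\C:|\alpha|=c\}$ and let $J\ge2$ be an integer.
Take parameters
\[
\theta=(\alpha_{r,0},\alpha_{r,1})_{1\le r\le J}\in\mathcal C^{2J}.
\]
For $S\in\{0,1\}^J$, $\e\in\{\pm1\}^J$ and $1\le r\le J$, define
\[
k(S,\e):=\prod_{m=1}^J\frac{1+\e_m\alpha_{m,S_m}}2,\qquad
k^r(S,\e):=\prod_{m\ne r}\frac{1+\e_m\alpha_{m,S_m}}2.
\]
These numbers are nonzero because $c\ne1$.
The first is labelled by $(S,\e)$, and the second by $r$ and $(S_m,\e_m)_{m\ne r}$.
Let $\mathcal U$ and $\mathcal V$ be the sets of numbers of the first and second kind.
If $\e^r$ denotes $\e$ with its $r$-th sign reversed, then
\begin{equation}\label{std}
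\big(k^r(S,\e);\,k(S,\e),\,k(S,\e^r)\big)
\end{equation}
satisfies $k_0=k_1+k_2$ and $k_1-k_2=\pm\alpha_{r,S_r}k_0$.
It is therefore a resonant triple, for the moment with entries in $\C$.

\begin{lem}\label{nondeg}
For $\theta$ in an open dense subset of $\mathcal C^{2J}$, the following hold.

(i) Different labels of the same kind give different numbers.

(ii) Every resonant triple with $k_1,k_2\in\mathcal U$, or with $k_0\in\mathcal V$ and one of $k_1,k_2$ in $\mathcal U$, has the form \eqref{std}.
\end{lem}

\begin{proof}
The quotient $\zeta$ of two of our numbers is a product of factors depending on distinct variables $\alpha=\alpha_{m,j}$.
Each factor has one of the forms
\[
\Big(\frac{1\pm\alpha}2\Big)^{\pm1},\qquad\Big(\frac{1+\alpha}{1-\alpha}\Big)^{\pm1}.
\]
If the labels differ, there is at least one factor, so $\zeta$ is not constant.

Suppose there are at least two factors.
The logarithmic derivative of a factor with respect to $\arg\alpha$ is a nonzero constant divided by $1\pm\alpha^{-1}$ or by $\alpha^{-1}-\alpha$.
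As $\alpha$ runs over $\mathcal C$, these expressions trace a circle and a nondegenerate ellipse, since $c\ne1$.
Neither is contained in a line.
We can therefore choose $\theta$ so that two of the logarithmic derivatives are linearly independent over $\R$.
It follows that the range of $\zeta$ has an interior point.

The resonance condition reads $|\zeta-1|^2=c^2|\zeta+1|^2$ for $\zeta=k_1/k_2$, and $|2\zeta-1|^2=c^2$ for $\zeta=k_1/k_0$.
Both describe circles, so neither holds identically in $\theta$ when $\zeta$ has two or more factors.
We remove the zero sets of these finitely many nontrivial real analytic functions of $\theta$, and also the sets $\{\zeta=1\}$ for different labels.
What remains is open and dense, and (i) holds there.

It remains to examine quotients with at most one factor.
In $k(S,\e)/k(S',\e')$, a coordinate with $S_m\ne S'_m$ contributes two factors, and a coordinate with $S_m=S'_m$ and $\e_m\ne\e'_m$ contributes one.
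A single factor thus means \eqref{std}.
No factor means $k_1=k_2$, which is not resonant since $c>0$.
In $k(S',\e')/k^r(S,\e)$, the coordinate $r$ always contributes one factor.
If there is no other, all the remaining coordinates agree, and we have \eqref{std} again.
\end{proof}

We use the following theorem of Moser \cite{M} on the finite Toda lattice
\begin{equation}\label{toda}
\dot x_j=(y_j-y_{j-1})x_j\quad(1\le j\le\ell),\qquad
\dot y_j=x_{j+1}^2-x_j^2\quad(0\le j\le\ell),
\end{equation}
where $x_0=x_{\ell+1}=0$.

\begin{lem}[Moser]\label{moser}
For real data with $x_1,\dots,x_\ell>0$, the solution of \eqref{toda} is global.
The symmetric tridiagonal matrix with diagonal entries $y_j$ and off-diagonal entries $x_j/\sqrt2$ has constant eigenvalues $\lambda_0>\dots>\lambda_\ell$, and $x_j(t)\to0$, $y_j(t)\to\lambda_j$ as $t\to+\infty$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{cascade}]
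\textbf{(I)} \emph{Reduction to a chain.}
By \eqref{R}, the circle $\mathcal C$ contains a point of the field $\mathbb K:=\Q+i\sqrt D\,\Q$.
Multiplying this point by $(1+it\sqrt D)/(1-it\sqrt D)$, $t\in\Q$, we see that $\mathcal C\cap\mathbb K$ is dense in $\mathcal C$.
Call $\theta$ \emph{admissible} if it has entries in $\mathbb K$ and belongs to the set of Lemma~\ref{nondeg}.
Admissible parameters are dense.
For such $\theta$, multiplication by a positive integer moves $\mathcal U$ and $\mathcal V$ into $\Lambda\setminus\{0\}$.
This changes neither the resonances nor ratios of $E_s$, so we omit the integer from the notation.

We look for a solution with $a$ supported in $\mathcal U$ and $b$ in $\mathcal V$.
By Lemma~\ref{nondeg}~(ii), the equations \eqref{RS} at all other frequencies are then satisfied.
Let $a_{k(S,\e)}=A_d$ when $\sum_mS_m=d$, and $b_{k^r(S,\e)}=B_d$ when $\sum_{m\ne r}S_m=d$.
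Only the triples \eqref{std} contribute, and \eqref{RS} becomes
\[
i\dot A_d=\big(dB_{d-1}+(J-d)B_d\big)\overline{A_d},\qquad i\dot B_d=A_d^2+A_{d+1}^2.
\]
Take $J=2h$ with $h>\ell$, and set
\[
A_{h+j}=\frac{i^jx_j}{\sqrt h}\quad(1\le j\le\ell),\qquad
B_{h+j}=\frac{i(-1)^jy_j}h\quad(0\le j\le\ell),
\]
with real $x_j,y_j$ and all other amplitudes zero.
Substitution shows that we obtain a solution $Z$ of \eqref{RS} provided that
\begin{equation}\label{chain}
\dot x_j=\Big(\big(1-\tfrac jh\big)y_j-\big(1+\tfrac jh\big)y_{j-1}\Big)x_j,\qquad \dot y_j=x_{j+1}^2-x_j^2,
\end{equation}
where $x_0=x_{\ell+1}=0$.
This system does not involve $\theta$, and it tends to \eqref{toda} as $h\to\infty$.

\textbf{(II)} \emph{The weights.}
For $\alpha\in\mathcal C$, put
\[
W(\alpha):=\Big|\frac{1+\alpha}2\Big|^{2s}+\Big|\frac{1-\alpha}2\Big|^{2s}.
\]
The two numbers $|\frac{1\pm\alpha}2|^2$ have sum $\kappa$.
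They are equal for $\alpha=ic$ and unequal for $\alpha=c$.
Since $t\mapsto t^s$ is strictly convex or strictly concave, $W(ic)\ne W(c)$.
Name these two points $\beta_0,\beta_1$ so that $W_0:=W(\beta_0)<W_1:=W(\beta_1)$, and put $g:=W_1/W_0>1$.

Written as a sum over labels, $E_s(Z)$ is a continuous function of $\theta$ on all of $\mathcal C^{2J}$.
Let $\theta_*$ be the point with $\alpha_{r,0}=\beta_0$ and $\alpha_{r,1}=\beta_1$ for all $r$.
There are $\binom Jd$ choices of $S$ for $A_d$, and $(J-d)\binom Jd$ choices of $r$ and $(S_m)_{m\ne r}$ for $B_d$.
Summing over the signs, we find that the value at $\theta_*$ is
\[
\sum_{j=0}^\ell\binom{2h}{h+j}W_0^{h-j-1}W_1^{h+j}\Big(\frac{W_0x_j^2}h+\frac{(h-j)y_j^2}{h^2}\Big).
\]
After division by $h^{-1}\binom{2h}hW_0^{h-1}W_1^h$, this quadratic form converges, as $h\to\infty$ with $\ell$ fixed, to
\[
\Phi(x,y):=\sum_{j=0}^\ell g^j\big(W_0x_j^2+y_j^2\big).
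\]

\textbf{(III)} \emph{Choice of parameters.}
First choose $\ell\ge1$ with $g^\ell>4G$.
Take the data
\[
y_0=-1,\qquad y_1=\dots=y_\ell=0,\qquad x_1=\dots=x_\ell=\eta>0,
\]
with $\eta$ so small that $\Phi\le2$ initially.
The least eigenvalue of a symmetric matrix does not exceed any diagonal entry, so $\lambda_\ell\le-1$ in Lemma~\ref{moser}.
Hence the solution of \eqref{toda} satisfies $y_\ell(T)^2\ge\frac12$ for some $T>0$.
Between the times $0$ and $T$, the quantity $\Phi$ thus grows by a factor at least $g^\ell/4>G$.

Next choose $h$ large.
By continuous dependence on parameters, the solution of \eqref{chain} with the same data exists on $[0,T]$, and by (II) the ratio $E_s(Z(T))/E_s(Z(0))$ evaluated at $\theta_*$ exceeds $G$.
Finally, choose an admissible $\theta$ so close to $\theta_*$ that this strict inequality persists.
By (I), this gives the required solution.
\end{proof}

\begin{thebibliography}{99}

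\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

\bibitem{B00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000), Part I, 32--56.

\bibitem{BG} H. Brezis and T. Gallouet, \emph{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. \textbf{4} (1980), 677--681.

\bibitem{BDST} A. V. Buryak, P. Di Trapani, D. V. Skryabin, and S. Trillo, \emph{Optical solitons due to quadratic nonlinearities: from basic physics to futuristic applications}, Phys. Rep. \textbf{370} (2002), 63--235.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

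\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque \textbf{389} (2017).

\bibitem{GTV} J. Ginibre, Y. Tsutsumi, and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. \textbf{151} (1997), 384--436.

\bibitem{GiG} F. Giuliani and M. Guardia, \emph{Sobolev norms explosion for the cubic NLS on irrational tori}, Nonlinear Anal. \textbf{220} (2022), 112865.

\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero, and M. Procesi, \emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. \textbf{25} (2023), 1497--1551.

\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. \textbf{17} (2015), 71--149.

\bibitem{H} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. \textbf{211} (2014), 929--964.

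\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi \textbf{3} (2015), e4.

\bibitem{HOT} N. Hayashi, T. Ozawa, and K. Tanaka, \emph{On a system of nonlinear Schr\"odinger equations with quadratic interaction}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{30} (2013), 661--690.

\bibitem{HKO} H. Hirayama, S. Kinoshita, and M. Okamoto, \emph{Well-posedness and ill-posedness for a system of periodic quadratic derivative nonlinear Schr\"odinger equations}, preprint (2024).

\bibitem{J} V. Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.

\bibitem{Ka} E. Kartashova, \emph{Nonlinear Resonance Analysis}, Cambridge University Press, 2010.

\bibitem{KS} S. Kinoshita and R. Schippa, \emph{Loomis--Whitney-type inequalities and low regularity well-posedness of the periodic Zakharov--Kuznetsov equation}, J. Funct. Anal. \textbf{280} (2021), 108904.

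\bibitem{Ki} N. Kishimoto, \emph{Local well-posedness for the Zakharov system on the multidimensional torus}, J. Anal. Math. \textbf{119} (2013), 213--253.

\bibitem{LO} R. Liu and T. Oh, \emph{Sharp local well-posedness of the two-dimensional periodic nonlinear Schr\"odinger equation with a quadratic nonlinearity $|u|^2$}, Math. Res. Lett. \textbf{31} (2024).

\bibitem{M} J. Moser, \emph{Finitely many mass points on the line under the influence of an exponential potential -- an integrable system}, Lecture Notes in Phys. \textbf{38}, Springer, 1975, 467--497.

\bibitem{O} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus}, preprint (2026), github.com/openai/math.

\bibitem{ZMR} V. E. Zakharov, S. L. Musher, and A. M. Rubenchik, \emph{Nonlinear stage of parametric wave excitation in a plasma}, JETP Lett. \textbf{19} (1974), 151--152.

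\bibitem{Z} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. \textbf{50} (1974), 189--201.

\end{thebibliography}

\end{document}
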